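\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Def}{Definition}

\begin{document}

\title[A short proof for Schlumprecht's space]{A short proof that Schlumprecht's space is complementably minimal and subsequentially prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{46B03, 46B20}

\maketitle

\noindent
{\bf Abstract} We give a short proof of the theorem of Androulakis and Schlumprecht that the space $S$ is complementably minimal and subsequentially prime. Both parts rest on one comparison inequality for block sequences, which comes from an explicit renorming. The argument shows that every block subspace of $S$ is isomorphic to $S$. Hence every basic sequence in $S$, whether or not its span is complemented, has a subsequence spanning a copy of $S$.

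\bigskip

\section{Introduction}

Schlumprecht's space $S$ was the first Banach space known to be arbitrarily distortable \cite{S}, and it underlies the construction of W.T.~Gowers and B.~Maurey \cite{GM}. G.~Androulakis and Th.~Schlumprecht \cite{AS} obtained two results towards the question of whether $S$ is prime. The first, due to Schlumprecht, is that $S$ is complementably minimal. The second is that $S$ is subsequentially prime. We give new proofs of these results in Sections 2 and 3.

\begin{Def}
A Banach space $X$ is {\em complementably minimal} if each of its closed infinite dimensional subspaces contains a copy of $X$ which is complemented in $X$. A space $X$ with a basis is {\em subsequentially prime} if each basic sequence in $X$ with complemented closed span has a subsequence whose closed span is isomorphic to $X$.
\end{Def}

By the work of A.~Pe{\l}czy\'nski \cite{P}, the spaces $c_0$ and $\ell_p$, $1\le p<\infty$, have both properties. P.G.~Casazza, N.J.~Kalton, D.~Kutzarova and M.~Masty{\l}o \cite{CKKM} used Schlumprecht's estimate to obtain superreflexive complementably minimal spaces, and A.~Manoussakis \cite{M} extended his theorem to a class of mixed Tsirelson spaces. Some special subspaces of $S$ are known to be isomorphic to $S$. These include the sums $(\sum\ell_\infty^{n_k})_S$, by a result of D.~Kutzarova and P.K.~Lin \cite{KL}, and the spans of blocks with constant coefficients (see \cite{F}).

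The proofs in \cite{AS} begin with an analysis of the numbers of pieces at which norms are attained. This feeds two inductions controlled by infinite products, and a third induction follows a stabilization argument. Here we need neither that analysis, nor the products, nor the stabilization. We write down an equivalent norm which satisfies the lower estimate of $S$ with $4n$ pieces in place of $n$, and we check this by a summation by parts (Lemma \ref{L:norm}). A short induction then compares two arbitrary block sequences (Theorem \ref{T:comp}). This comparison supplies the equivalences and the projections for both results.

The second result comes out in a stronger form: every block subspace of $S$ is isomorphic to $S$ (Theorem \ref{T:block}). For complemented block subspaces this was asked in \cite{AS}. Since $S$ is not isomorphic to $c_0$ or to any $\ell_p$, it also answers negatively the block homogeneous basis problem \cite[Question 2.7]{F}, \cite[Problem 6]{DLT}. Moreover, we do not have to know that complementation passes to subsequences. That step is used in \cite{AS}, and it is not automatic for conditional basic sequences.

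Several ideas are borrowed. An equivalent norm which allows more pieces appears, implicitly defined, in \cite[Lemma 3.3]{AS}. The splitting into head and tail in the proof of Theorem \ref{T:comp}, and the two-piece induction hypothesis, are also modelled on \cite{AS}. Related comparisons of sequences of averages were made by A.~Manoussakis and A.M.~Pelczar \cite{MP}, using trees of functionals. Lemma \ref{L:av} is the usual blocking argument of R.C.~James, as in \cite{S,GM}. The vectors in Lemma \ref{L:model} are relatives of the ``yardsticks'' of \cite{KL}. The repetition of blocks in the proof of Theorem \ref{T:block} goes back to W.B.~Johnson and to \cite[Proposition 6.3]{BCLT}, and it was applied to $S$ in \cite{KL}.

We now fix the notation. Let $(e_i)$ be the unit vector basis of the space $c_{00}$ of finitely supported real sequences, and let $(e_i^*)$ be the coordinate functionals. The restriction of $x$ to $E\subset\N$ is denoted by $Ex$. We write $E<F$ if $\max E<\min F$, and $x<y$ if $\supp x<\supp y$. Empty sets and zero vectors may occur in finite chains of such inequalities, and are then ignored. A {\em block sequence} is an infinite sequence $x_1<x_2<\cdots$ of nonzero vectors, and its closed span $[x_i]$ is a {\em block subspace}. For a finite set $I$ of indices we put $x_I=\sum_{i\in I}x_i$. We write $X\approx Y$ for isomorphic spaces.

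Let $f(n)=\log_2(n+1)$, so that $f(n^l)\le lf(n)$ for $l\in\N$. The space $S$ is the completion of $c_{00}$ under the norm determined by
\begin{equation}\label{E:S}
\|x\|=\|x\|_{\ell_\infty}\vee\max_{n\ge2}\frac{N_n(x)}{f(n)},
\qquad\text{where}\quad
N_n(x)=\max_{E_1<\dots<E_n}\sum_{j=1}^n\|E_jx\|.
\end{equation}
The basis $(e_i)$ is $1$-unconditional, so the $E_j$ may be taken to be intervals. It is also $1$-subsymmetric, so $\|x\|$ depends only on the ordered list of nonzero coordinates of $x$. The norms $N_n$ increase with $n$, and
\[
\|x\|=N_1(x)\le N_n(x)\le\min\{f(n)\|x\|,\|x\|_{\ell_1}\},\qquad N_{2n}(x)\le 2N_n(x).
\]
The only further fact about $S$ which we quote is the formula \cite[Lemma 4]{S}
\begin{equation}\label{E:flat}
\|e_1+\dots+e_n\|=n/f(n).
\end{equation}

\section{Schlumprecht's space is complementably minimal}

This section is devoted to the first result.

\begin{Thm}\label{T:min}
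Every closed infinite dimensional subspace of $S$ contains a copy of $S$ which is complemented in $S$.
\end{Thm}

We start with the standard supply of vectors on which $N_n$ is small.

\begin{Lem}\label{L:av}
Let $n\in\N$.
\begin{enumerate}
\item[(a)] If $w_1<\dots<w_n$, then $N_n(\sum_j w_j)\le 2n\max_j\|w_j\|$.
\item[(b)] The linear span of any block sequence contains a vector $z$ with $\|z\|=1$ and $N_n(z)\le4$.
\end{enumerate}
\end{Lem}

\begin{proof}
Any $n$ successive intervals cut the $w_j$ into at most $2n$ nonzero pieces, which gives (a). For (b) it is therefore enough to find nonzero $w_1<\dots<w_n$ in the span with $\|\sum_j w_j\|\ge\frac n2\max_j\|w_j\|$. Suppose there are none, and normalize the sequence. By induction on $l$, each sum of $n^l$ consecutive terms has norm at most $(n/2)^l$. By \eqref{E:S} its norm is at least $n^l/f(n^l)$. Thus $2^l\le lf(n)$ for all $l$, which is false.
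\end{proof}

Our main tool is the following inequality. Its proof is given at the end of the section.

\begin{Thm}\label{T:comp}
Let $x_1<\dots<x_s$ and $y_1<\dots<y_s$ be in $c_{00}$, and put $d_i=\sum_{j<i}\#\supp x_j$. If
\[
N_k(x_i)\le N_k(y_i)\quad\text{whenever } i\le s \text{ and } 1\le k\le 2^{d_i},
\]
then $\|\sum_i x_i\|\le 84\,\|\sum_i y_i\|$.
\end{Thm}

We apply it through the next notion. Fix $C=1000$.

\begin{Def}
Let $x\in c_{00}$ with $\|x\|=1$, and let $m\in\N$. A vector $z\in c_{00}$ is an {\em $m$-model} of $x$ if there is a functional $z^*$, supported in $\supp z$, such that $z^*(z)=1$ and
\[
N_k(z)\le CN_k(x),\qquad |z^*(w)|\,N_k(x)\le CN_k(w)
\]
for all $k\le m$ and $w\in c_{00}$.
\end{Def}

\begin{Prop}\label{P:model}
Let $(x_i)$ be a normalized block sequence and let $(z_i)$ be a block sequence. Suppose that each $z_i$ is a $2^{p_i}$-model of $x_i$, where $p_i=\sum_{j<i}(\#\supp x_j+\#\supp z_j)$. Then $(z_i)$ is equivalent to $(x_i)$, and $[z_i]$ is complemented in $S$.
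\end{Prop}

\begin{proof}
Let $(a_i)$ and $w$ be in $c_{00}$, and let $w_i$ be the restriction of $w$ to $\supp z_i$. Apply Theorem \ref{T:comp} first to $(a_iz_i)$ and $(Ca_ix_i)$, and then to $(z_i^*(w_i)x_i)$ and $(Cw_i)$. We get
\[
\Big\|\sum a_iz_i\Big\|\le84C\Big\|\sum a_ix_i\Big\|,\qquad
\Big\|\sum z_i^*(w)x_i\Big\|\le84C\|w\|.
\]
So $Vx_i=z_i$ and $Uw=\sum z_i^*(w)x_i$ define bounded operators $V:[x_i]\to S$ and $U:S\to[x_i]$. Since $UV$ is the identity, $V$ is an isomorphism onto $[z_i]$ and $VU$ is a projection onto $[z_i]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:min}]
Let $X$ be the given subspace. A gliding hump argument gives vectors $u_i\in X$ and a normalized block sequence $(b_i)$ with $\sum\|u_i-b_i\|<1$. Let $b_i^*$ be a norming functional of $b_i$ supported in $\supp b_i$. Then $\mathrm{Id}+\sum b_i^*\otimes(u_i-b_i)$ is an automorphism of $S$ which maps $[b_i]$ into $X$. We may therefore assume that $X=[b_i]$.

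We have $N_k(e_i)=1$ for all $k$. Hence any normalized $z\in c_{00}$ with $N_m(z)\le4$ is an $m$-model of $e_i$: take for $z^*$ a norming functional supported in $\supp z$. Applying Lemma \ref{L:av}(b) to tails of $(b_i)$, we choose $z_1<z_2<\cdots$ in $X$ one after another so that Proposition \ref{P:model} applies with $x_i=e_i$. Then $[z_i]$ is the required copy of $S$.
\end{proof}

For the proof of Theorem \ref{T:comp} we renorm $S$. Put $t_j=(1+j/20)^{-2}$ for $j\ge0$, and for $x\in c_{00}$ define
\[
\tn{x}=\sum_{j=0}^\infty(t_j-t_{j+1})N_{2^j}(x),\qquad
M_n(x)=\max_{E_1<\dots<E_n}\sum_{j=1}^n\tn{E_jx}.
\]
By concatenating families of intervals we see that
\begin{equation}\label{E:cat}
\sum_{i=1}^lN_{k_i}(E_ix)\le N_{k_1+\dots+k_l}(x)\quad\text{if }E_1<\dots<E_l,
\end{equation}
and that the same holds with $M$ in place of $N$.

\begin{Lem}\label{L:norm}
For $x\in c_{00}$, $k\ge1$ and $n\ge2$ we have
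\[
N_k(x)\le M_k(x)\le21N_k(x)\qquad\text{and}\qquad M_{4nk}(x)\le f(n)M_k(x).
\]
\end{Lem}

\begin{proof}
It suffices to treat $k=1$. For the second inequality this is seen by arranging $4nk$ intervals into $k$ groups of $4n$.

Put $\nu_j=N_{2^j}(x)$. This sequence is nondecreasing and eventually constant, and $\nu_j\le(j+1)\nu_0$. The weights $t_j-t_{j+1}$ are positive and have sum $1$, and
\[
\sum_{j\ge0}j(t_j-t_{j+1})=\sum_{j\ge1}t_j\le20 .
\]
Hence $\|x\|\le\tn{x}\le21\|x\|$.

Let $a=\lceil\log_2(4n)\rceil$ and $b=a+20$. By \eqref{E:cat} and the same estimates,
\[
M_{4n}(x)\le\sigma:=\sum_{j\ge0}(t_j-t_{j+1})\nu_{j+a}\le(b+1)\nu_0 .
\]
The sequence $(t_j)$ decreases and satisfies $t_{i+j}\ge t_it_j$. So summation by parts gives
\[
\tn{x}-\nu_0=\sum_{j\ge1}t_j(\nu_j-\nu_{j-1})
\ge t_a\sum_{j\ge1}t_{(j-a)\vee0}\,(\nu_j-\nu_{j-1})=t_a(\sigma-\nu_0).
\]
Since $t_a=400/b^2$, it follows that
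\[
\tn{x}\ge(1-t_a)\frac{\sigma}{b+1}+t_a\sigma=\frac{1+400/b}{b+1}\,\sigma .
\]
Finally, $b\le f(n)+23$ and $f(n)\ge3/2$, so $400f(n)/b\ge600/24.5>24$. Thus $f(n)(1+400/b)\ge f(n)+24\ge b+1$, and $\sigma\le f(n)\tn{x}$.
\end{proof}

The next lemma records how $n$ intervals cut a sum of blocks.

\begin{Lem}\label{L:cut}
Let $x_1<\dots<x_s$ be nonzero, let $I\subset\{1,\dots,s\}$ be an interval, and let $n\in\N$. Then $I$ is the disjoint union of intervals $I_1,\dots,I_n$, possibly empty, and a set $D$ with $\#D\le n$, such that
\[
N_n(x_I)\le\sum_{j=1}^n\|x_{I_j}\|+\sum_{i\in D}N_{k_i}(x_i)
\]
for some positive integers $k_i\le n$ with $\sum_{i\in D}k_i\le2n$. If $N_n(x_I)>\|x_I\|$, then no $I_j$ equals $I$.
\end{Lem}

\begin{proof}
Take intervals $E_1<\dots<E_n$ at which $N_n(x_I)$ is attained, and enlarge them so that they cover $\supp x_I$. Let $I_j=\{i\in I:\supp x_i\subset E_j\}$, and let $D$ be the rest of $I$. For $i\in D$ let $k_i\ge2$ be the number of the $E_j$ which meet $\supp x_i$. There are at most $n-1$ cuts, so $\sum_{i\in D}(k_i-1)\le n-1$. This gives the bounds on $\#D$ and $\sum k_i$, and the estimate is the triangle inequality. If some $I_j$ equals $I$, the estimate reads $N_n(x_I)\le\|x_I\|$.
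\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comp}]
We may discard the indices with $x_i=0$. We show by induction on $\#I$ that
\begin{equation}\label{E:ind}
\|x_I\|\le2M_2(y_I)\quad\text{for every interval }I\subset\{1,\dots,s\}.
\end{equation}
This is enough, since $M_2\le42\|\cdot\|$.

The hypothesis with $k=1$ gives $\|x_i\|_{\ell_\infty}\le\|x_i\|\le\|y_i\|$. So \eqref{E:ind} holds if $\|x_I\|=\|x_I\|_{\ell_\infty}$. Otherwise there is an $n\ge2$ with $N_n(x_I)=f(n)\|x_I\|>\|x_I\|$. Split $I$ into the head $H=\{i\in I:2^{d_i}<n\}$ and the tail $T=I\setminus H$, so that $H<T$.

Suppose that $H\neq\emptyset$, and let $r=\max H$. The vector $x_H-x_r$ has at most $d_r\le f(n)$ nonzero coordinates, each of modulus at most $\|y_H\|$. Therefore
\[
N_n(x_H)\le\|x_H-x_r\|_{\ell_1}+f(n)\|x_r\|\le2f(n)\tn{y_H}.
\]
The resulting bound is trivial if $H=\emptyset$.

Now apply Lemma \ref{L:cut} to $T$. The intervals $I_j$ are proper subsets of $I$, also when $T=I$. For $i\in D$ we have $k_i\le n\le2^{d_i}$. The induction hypothesis, the assumption of the theorem, \eqref{E:cat} and Lemma \ref{L:norm} give
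\[
N_n(x_T)\le2\sum_{j=1}^nM_2(y_{I_j})+\sum_{i\in D}M_{k_i}(y_i)
\le2M_{4n}(y_T)\le2f(n)\tn{y_T}.
\]
Adding the two bounds and dividing by $f(n)$, we obtain
\[
\|x_I\|\le2\tn{y_H}+2\tn{y_T}\le2M_2(y_I).\qedhere
\]
\end{proof}

\section{Schlumprecht's space is subsequentially prime}

We prove the second result without the complementation hypothesis.

\begin{Thm}\label{T:prime}
Every basic sequence in $S$ has a subsequence whose closed span is isomorphic to $S$. In particular, $S$ is subsequentially prime.
\end{Thm}

This will be a direct consequence of the corresponding statement for block sequences, where no subsequence is needed.

\begin{Thm}\label{T:block}
Every block subspace of $S$ is isomorphic to $S$, and hence to its own square.
\end{Thm}

In view of Proposition \ref{P:model}, the point is to find models of an arbitrary vector $x$. We build them from vectors with constant coefficients and very different lengths. These are interlaced so that repeated halving separates the lengths exactly at the scales $k$ at which $N_k(x)$ doubles.

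\begin{Lem}\label{L:model}
For every $m\in\N$, every normalized $x\in c_{00}$ has an $m$-model, whose support may start as far to the right as we wish.
\end{Lem}

\begin{proof}
We may assume that $m=2^h$. For $0\le j\le h$ let $c_j$ be the largest power of $2$ not exceeding $N_{2^j}(x)$, and put $c=c_h$. Then $c_0=1$ and $c_j/c_{j-1}\in\{1,2\}$.

Identify $\{1,\dots,m\}$ with $\{0,1\}^h$ in the lexicographic order. The {\em colour} of an index is the list of its digits in those positions $j$ for which $c_j=2c_{j-1}$. There are $c$ colours, which we number $1,\dots,c$. Fixing the first $j$ digits defines a {\em dyadic interval of level $j$}. Exactly $c/c_j$ colours occur in it, each of them $2^{-j}c_jm/c$ times.

For an interval $I\subset\{1,\dots,m\}$ put
\[
\mu(I)=\frac cm\,\max_{\gamma\le c}\#\{i\in I: i\text{ has colour }\gamma\}.
\]
Then
\begin{equation}\label{E:mu}
\mu(I)\le\Big(\frac{\#I}m+\frac4k\Big)N_k(x)\quad\text{for all }k\in\N.
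\end{equation}
Indeed, for $k>m$ this holds because $c\le N_k(x)$. For $k\le m$ choose $j$ with $2^j\le k<2^{j+1}$. As $I$ meets at most $2^j\#I/m+2$ dyadic intervals of level $j$, we have $\mu(I)\le(\#I/m+2^{1-j})c_j$, and \eqref{E:mu} follows.

Choose integers $m\le n_1<\dots<n_c$ with
\[
f(n_1)\ge4m\qquad\text{and}\qquad f(n_{\gamma+1})\ge mf(n_\gamma^2)\quad(\gamma<c).
\]
Take intervals $F_1<\dots<F_m$, as far to the right as we wish, with $\#F_i=n_\gamma^2$ when $i$ has colour $\gamma$. Define
\[
v_i=\frac{f(\#F_i)}{\#F_i}\sum_{q\in F_i}e_q,\qquad
v_i^*=\frac1{f(\#F_i)}\sum_{q\in F_i}e_q^*,
\]
\[
z_i=\frac cm\,v_i,\qquad z=\sum_{i=1}^mz_i,\qquad z^*=\frac1c\sum_{i=1}^mv_i^* .
\]
Clearly $z^*(z)=1$. Let $i$ have colour $\gamma$. By \eqref{E:flat}, $v_i$ is normalized and is a sum of $n_\gamma$ successive vectors of norm at most $2/n_\gamma$. With Lemma \ref{L:av}(a) we get
\begin{equation}\label{E:v}
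\|v_i\|=1,\qquad N_{n_\gamma}(v_i)\le4,\qquad\|v_i\|_{\ell_1}=f(n_\gamma^2).
\end{equation}

\smallskip
\noindent{\em The estimate for $z^*$.}
A sum of distinct $v_i^*$ of one colour $\gamma$ has norm at most $f(mn_\gamma^2)/f(n_\gamma^2)\le2$, by \eqref{E:S}. So the part of $z^*$ which belongs to a dyadic interval of level $j$ has norm at most $2/c_j$. Given $k\le m$, choose $j$ with $2^j\le k<2^{j+1}$. Then $N_k(x)\le2N_{2^j}(x)\le4c_j$, and for $w\in c_{00}$,
\[
|z^*(w)|\,N_k(x)\le\frac2{c_j}N_{2^j}(w)\cdot4c_j\le8N_k(w).
\]

\smallskip
\noindent{\em The estimate for $z$.}
We show by induction on $\#I$ that every interval $I\subset\{1,\dots,m\}$ satisfies
\begin{equation}\label{E:z}
\|z_I\|\le4\Big(\frac{\#I}m+\frac4k\Big)M_k(x)\quad\text{for all }k\in\N.
\end{equation}
If $\|z_I\|=\|z_I\|_{\ell_\infty}$, then $\|z_I\|\le\mu(I)$ and \eqref{E:mu} applies. Otherwise $I\ne\emptyset$ and $N_n(z_I)=f(n)\|z_I\|$ for some $n\ge2$.

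Suppose first that $n>n_1$, and let $\gamma$ be the largest colour with $n_\gamma<n$. If $i$ has colour greater than $\gamma$, then $N_n(v_i)\le4$ by \eqref{E:v}. If it has colour less than $\gamma$, then $N_n(v_i)\le\|v_i\|_{\ell_1}\le f(n_{\gamma-1}^2)$. In both cases $N_n(v_i)\le f(n)/m$. For colour $\gamma$ we use $N_n(v_i)\le f(n)$. Summing over $i\in I$ gives $\|z_I\|\le\mu(I)+c/m\le2\mu(I)$, and \eqref{E:mu} applies again.

Suppose now that $n\le n_1$, and apply Lemma \ref{L:cut}. The intervals $I_j$ are proper subsets of $I$, so they satisfy \eqref{E:z}. For $i\in D$ we have $N_{k_i}(z_i)\le4c/m=4\mu(\{i\})$, which we estimate by \eqref{E:mu}. There are at most $2n$ terms in all, and so
\begin{equation}\label{E:zn}
N_n(z_I)\le4\Big(\frac{\#I}m+\frac{8n}l\Big)M_l(x)\quad\text{for all }l\in\N.
\end{equation}
Take $l=2nk$. Since $M_{2nk}(x)\le f(n)M_k(x)$ by Lemma \ref{L:norm}, division by $f(n)$ gives \eqref{E:z}. This completes the induction.

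Now that \eqref{E:z} is known for all intervals, the derivation of \eqref{E:zn} is valid for every $I$ and every $n\le n_1$. With $I=\{1,\dots,m\}$ and $l=n\le m$ it yields
\[
N_n(z)\le36M_n(x)\le756N_n(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:block}]
Given a normalized block sequence, Lemma \ref{L:model} lets us choose, one after another, models of its terms as required in Proposition \ref{P:model}. Thus every block subspace is isomorphic to a complemented subspace of $S$.

Let $Y=[x_i]$ be a block subspace. Let $W$ be the block subspace spanned by successive translates of the vectors
\[
x_1;\quad x_1,x_2;\quad x_1,x_2,x_3;\quad\dots
\]
in this order. The last terms of the groups form a copy of $(x_i)$, and deleting them leaves the same list as before. As $(e_i)$ is unconditional and subsymmetric, $W\approx W\oplus Y$. For the same reason $S\approx S\oplus S$.

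We finish with Pe{\l}czy\'nski's decomposition method. The first paragraph gives $S\approx W\oplus A$ for some space $A$, and Theorem \ref{T:min} gives $Y\approx S\oplus B$ for some space $B$. Hence
\[
S\approx W\oplus A\approx Y\oplus W\oplus A\approx Y\oplus S\approx B\oplus S\oplus S\approx B\oplus S\approx Y.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:prime}]
By the proof of Theorem \ref{T:min}, every block sequence has a further normalized block sequence equivalent to $(e_i)$. So, by \eqref{E:flat}, no block sequence is equivalent to the unit vector basis of $c_0$ or $\ell_1$, and $S$ contains neither space. A space with an unconditional basis which contains neither $c_0$ nor $\ell_1$ is reflexive, by James' theorem \cite[Theorem 1.c.12]{LT}.

Let $(x_i)$ be a basic sequence in $S$, which we may normalize. Any weak cluster point of $(x_i)$ lies in $[x_i]$ and is annihilated by all the coordinate functionals of $(x_i)$, so it is $0$. By reflexivity $(x_i)$ is weakly null. The Bessaga--Pe{\l}czy\'nski selection principle \cite[Proposition 1.a.12]{LT} now gives a subsequence equivalent to a block sequence. By Theorem \ref{T:block} its closed span is isomorphic to $S$.
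\end{proof}

\end{document}
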